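\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Relaxation limit of the Jin--Xin system]{Relaxation limit from the multidimensional Jin--Xin system to the entropy solution of a scalar conservation law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zero relaxation limit of the Jin--Xin system for a scalar conservation law in several space dimensions, where the system has neither a maximum principle nor an $L^1$-contraction. For arbitrary bounded data and every sufficiently large fixed relaxation speed, we prove convergence to the Kru\v{z}kov entropy solution on every bounded time interval. No convexity or nondegeneracy of the flux is assumed. For data of small oscillation, mollified at the relaxation length, the strict subcharacteristic condition suffices. The proof splits the damped wave operator into a heat-like part and an exponentially damped wave part, as in the non-delay limit of Inui and Machihara, but makes the splitting with a nonnegative causal kernel.
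\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
This paper concerns the relaxation system
\begin{align}
\label{JX}
\tag{JX$_\eps$}
\begin{cases}
\partial_t u_\eps+\div v_\eps=0, & (t,x)\in(0,\infty)\times\R^d,\\
\partial_t v_\eps+a^2\nabla u_\eps=\eps^{-1}(f(u_\eps)-v_\eps), & (t,x)\in(0,\infty)\times\R^d,\\
(u_\eps(0),v_\eps(0))=(u_{0,\eps},v_{0,\eps}), & x\in\R^d,
\end{cases}
\end{align}
where $u_\eps$ is real valued, $f:\R\to\R^d$ is the flux, $\eps>0$ is the relaxation time, and $a>0$ is a fixed speed. Jin and Xin \cite{JiXi95} introduced it as a semilinear approximation of
\begin{align}
\label{CL}
\tag{CL}
\partial_t u+\div f(u)=0,\qquad u(0)=u_0,
\end{align}
and it underlies their relaxation schemes. They allow a different speed in each coordinate direction. A dilation of the coordinates reduces that case to \eqref{JX}.

For $u_0\in L^\infty$, Kru\v{z}kov \cite{Kru70} proved that \eqref{CL} has a unique bounded solution $u\in C([0,\infty);L^1_{\rm loc})$ such that
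\begin{align}
\label{kru}
\partial_t|u-k|+\div\bigl(\sgn(u-k)(f(u)-f(k))\bigr)\le0\quad\text{for all }k\in\R.
\end{align}
It is called the entropy solution. The basic question about \eqref{JX} is whether $u_\eps$ converges to it as $\eps\to0$. Constant states are linearly stable only under the subcharacteristic condition $|f'|\le a$ (see \cite{Liu87,CLL94}), so $a$ must be large enough.

For $d=1$, Natalini \cite{Nat96} answered the question affirmatively. The system is then quasimonotone in the variables $au_\eps\pm v_\eps$, which gives a comparison principle and an $L^1$-contraction. See \cite{Ser00,Bia06} for one-dimensional systems.

For $d\ge2$ this structure is lost. Eliminating $v_\eps$ gives the damped wave equation
\begin{align}
\label{dw}
\eps(\partial_t^2-a^2\Delta)u_\eps+\partial_tu_\eps+\div f(u_\eps)=0,
\end{align}
and even for $f=0$ the flow of \eqref{JX} is unbounded on $L^1$ and on $L^\infty$ (see \cite{Bre66}). Katsoulakis and Tzavaras \cite{KaTz97} and Natalini \cite{Nat98} proved convergence for other multidimensional relaxation models, which are monotone by design. For \eqref{JX} itself, convergence holds while the limit is smooth \cite{Yon99}, and there are stability results for planar shock profiles \cite{LuXi97}.

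The closest work is that of Hwang and Tzavaras \cite{HwTz02}. By an energy estimate and velocity averaging, they obtained subsequential convergence to a weak solution for nondegenerate fluxes. Their method bounds the entropy production but does not give its sign. Indeed, if $U$ is convex and $Q'=U'f'$, then
\begin{align*}
\partial_tU(u_\eps)+\div Q(u_\eps)+\eps(\partial_t^2-a^2\Delta)U(u_\eps)
=\eps U''(u_\eps)\bigl(|\partial_tu_\eps|^2-a^2|\nabla u_\eps|^2\bigr),
\end{align*}
and the right-hand side is indefinite. The sign matters: other approximations which dissipate the quadratic entropy produce shocks violating \eqref{kru} (see \cite{JMS95}). To our knowledge, the identification of the limit for general fluxes in $d\ge2$ has remained open, however large the fixed speed $a$ is.

Our approach comes from the non-delay limit of Inui and Machihara \cite{InMa21}. They studied $\tau\partial_t^2u-\Delta u+\partial_tu=\pm|u|^{p-1}u$ as $\tau\to0$. Building on \cite{MNO02}, they obtained estimates uniform in $\tau$ by treating frequencies below $\tau^{-1/2}$ as a heat flow and higher frequencies as exponentially damped waves. A related threshold is used in \cite{CrSh23} for the diffusive limit of small regular solutions of the Jin--Xin system. If $t$ and $x$ are measured in units of $a^2\eps$, then \eqref{dw} becomes
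\begin{align*}
\tau\partial_t^2u-\Delta u+\partial_tu=-\div f(u),\qquad\tau=a^{-2}.
\end{align*}
Thus the linear part is theirs. The difference is that $\tau$ is now fixed, while the length of the time interval tends to infinity. Closeness to the parabolic equation on unit intervals is therefore not enough, and the errors must be prevented from accumulating.

\subsection{Main result}
Let $d\ge1$, $\beta\in(0,1)$, $\bar u\in\R$ and $M>0$. We assume
\begin{align}
\label{data}
\|u_{0,\eps}-\bar u\|_{L^\infty}\le M,\qquad\|v_{0,\eps}-f(\bar u)\|_{L^\infty}\le aM.
\end{align}
Waves issued from such data can focus and become unbounded. We therefore begin with globally Lipschitz fluxes, for which \eqref{JX} has a unique solution in $C([0,\infty);L^2_{\rm loc})$. Put $\osc f'=\sup_{r,s}|f'(r)-f'(s)|$. Our condition on $f\in C^{1,1}$ is
\begin{align}
\label{flux}
\|f'\|_{L^\infty}\le\beta a,\qquad\osc f'+M\|f''\|_{L^\infty}\le\kappa_*a.
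\end{align}

The first result replaces the maximum principle.

\begin{theorem}[Uniform bound]
\label{thm1}
There exist $\kappa_*>0$ and $C>0$, depending only on $d$ and $\beta$, such that \eqref{data} and \eqref{flux} imply
\begin{align*}
\sup_{t\ge0,\ x\in\R^d}\ \frac1{(a\eps)^d}\int_{B(x,a\eps)}|u_\eps(t,y)-\bar u|^2\,dy\le CM^2
\end{align*}
for every $\eps>0$.
\end{theorem}

The second is our main theorem.

\begin{theorem}[Convergence to the entropy solution]
\label{thm2}
There exists $\kappa_*=\kappa_*(d,\beta)>0$ with the following property. Assume \eqref{data}, \eqref{flux}, and
\begin{align*}
(u_{0,\eps},v_{0,\eps})\to(u_0,v_0)\quad\text{in }L^2_{\rm loc}(\R^d)\text{ as }\eps\to0.
\end{align*}
Let $u$ be the entropy solution of \eqref{CL}. Then, for every $T>0$ and every ball $B$,
\begin{align*}
\lim_{\eps\to0}\|u_\eps-u\|_{L^\infty(0,T;L^2(B))}=0.
\end{align*}
\end{theorem}

\begin{remark}
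Let $f'$ and $f''$ be bounded, and let the data be any bounded functions. Then \eqref{data} and \eqref{flux} hold for all $a\ge a_0$, where $a_0$ is independent of $\eps$ and $T$. We do not require $v_0=f(u_0)$.
\end{remark}

If the data are smoothed at the relaxation length, no condition on $f$ at infinity is needed. Fix $0\le\rho\in C_0^\infty(\R^d)$ with integral one, put $\rho_r=r^{-d}\rho(\cdot/r)$, and fix an integer $s>\max\{1,d/2\}$.

\begin{theorem}[General smooth flux]
\label{thm3}
There exist $C_*,\kappa_*>0$, depending only on $d,\beta,\rho,s$, with the following property. Let $(u_0,v_0)$ obey the bounds \eqref{data}, and take $(u_{0,\eps},v_{0,\eps})=\rho_{a\eps}*(u_0,v_0)$. Let $f\in C^\infty$ satisfy
\begin{align}
\label{flux2}
|f'(\bar u)|\le\beta a,\qquad\max_{2\le j\le s}\ \max_{|r-\bar u|\le2C_*M}M^{j-1}|f^{(j)}(r)|\le\kappa_*a.
\end{align}
Then \eqref{JX} has a global smooth solution with $|u_\eps-\bar u|\le C_*M$, and the conclusion of Theorem \ref{thm2} holds.
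\end{theorem}

\begin{remark}
Theorem \ref{thm3} covers any smooth flux, for example $f(u)=(u^2/2,\dots,u^{d+1}/(d+1))$, in two situations: (i) $M$ is arbitrary and $a$ is large; (ii) $a$ is any number greater than $|f'(\bar u)|$ and $M$ is small. We do not decide whether $\|f'\|_{L^\infty}<a$ alone suffices for data of large oscillation.
\end{remark}

\subsection{Plan of proofs}
Fix a level $k$ and put $w=u_\eps-k$. In Section \ref{sec2} we split $w$ into a heat-like part $W=Kw$ and a damped wave part, following the principle of \cite{InMa21}. An ordinary frequency cut-off would destroy all information on signs. We use instead a damped power $K$ of the retarded wave propagator, whose kernel is nonnegative by the formula of M. Riesz \cite{Rie49}. The wave part is estimated in $L^2$ on light cones and eliminated. This leaves an equation $W=HW$, up to an initial layer, in which $H$ is close to $K$.

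If $H$ preserved positivity, we would get $|W|\le H|W|$, and \eqref{kru} would follow as for monotone difference schemes \cite{CrMa80}. In Section \ref{sec3} we estimate the failure of positivity. The operator $H-K$ carries a coefficient of size $O(|w|)$. Hence it can compete with $K$ only through distant points at which $w$ is not very small. Such a point has an ancestor of comparable size in the remote past. The influence of that ancestor either arrives by slow diffusion and dominates the error, or is cancelled on the way by values of $W$ of the opposite sign. In the second case the cancellation dissipates more entropy than the error can create.

In Section \ref{sec4} we deduce the uniform bound and the inequalities \eqref{kru}, and conclude by DiPerna's uniqueness theorem for measure-valued solutions \cite{DiP85}.

\section{Preliminaries}
\label{sec2}

\subsection{Notation}
We write $z=(t,x)$, $z'=(t',x')$, $\Box=\partial_t^2-\Delta$ and $g^\pm=\max\{\pm g,0\}$. The relation $z'\preceq z$ means $|x-x'|\le t-t'$. An operator is called causal if its output at $z$ depends only on the input on $\{z'\preceq z\}$. We put
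\begin{align*}
g^\sharp(z)=\|g(t)\|_{L^2(B(x,1))},\qquad X=\{g:\sup_{z\in\R^{1+d}}g^\sharp(z)<\infty\}.
\end{align*}
Constants, including those implicit in $\lesssim$, depend only on $d$ and $\beta$ unless a parameter is displayed.

We normalize the problem. Subtract $(\bar u,f(\bar u))$ from the unknowns, divide $x$ and $v_\eps$ by $a$, and multiply the unknowns by a constant. In this way we may assume that $a=1$, $\bar u=0$, $f(0)=0$, and that $M\in(0,1)$ is a constant of our choice, to be fixed in Section \ref{sec4.1}. With $\kappa=\kappa_*/M$ we have
\begin{align}
\label{norm}
\|f'\|_{L^\infty}\le\beta,\qquad\osc f'\le\kappa,\qquad\|f''\|_{L^\infty}\le\kappa.
\end{align}
The number $\kappa$ is chosen last. Both \eqref{JX} and \eqref{CL} propagate at speed at most one, so we may assume that the data are supported in a fixed ball. No constant below depends on this ball.

Until Section \ref{sec4.3}, $u$ denotes $u_\eps(2\eps t,2\eps x)$, extended by zero for $t<0$, and $(u_0,v_0)$ denotes the rescaled data. Then, on $\R^{1+d}$,
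\begin{align}
\label{micro}
\Box u+2\partial_tu+2\div f(u)=S,\qquad S=\delta_0'(t)u_0+\delta_0(t)(2u_0-\div v_0).
\end{align}
We set $I=\|(u_0,v_0)\|_{L^2}$ and $\gamma=(1-\beta)/4$.

\subsection{Symbols}
Let $c\in\R^d$ with $|c|\le\beta$. Put $m^2=1-|c|^2$ and $\theta(z)=t-c\cdot x$, so that
\begin{align}
\label{theta}
\theta(z-z')\ge4\gamma(t-t')\quad\text{if }z'\preceq z.
\end{align}
The operator
\begin{align*}
P=e^{-\theta}\Box e^{\theta}=\Box+2\partial_t+2c\cdot\nabla+m^2
\end{align*}
has the symbol $p=m^2+|\xi|^2-\xi_0^2+2i(\xi_0+c\cdot\xi)$. If $|\xi_0+c\cdot\xi|$ is at most a small multiple of $1+|\xi|$, then $\operatorname{Re}p\gtrsim(1+|\xi|)^2$. Therefore
\begin{align}
\label{symbol}
|p(\xi_0,\xi)|\gtrsim1+|\xi|.
\end{align}
In particular, $R=m^2P^{-1}$ is defined on $\cS$ and on $\cS'$. With $n=d+2$, we set
\begin{align*}
K=R^n,\qquad\Sigma=m^{-2}\sum_{j=1}^nR^j,\qquad L=-2\Sigma\div.
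\end{align*}
A telescoping sum gives
\begin{align}
\label{tele}
\Sigma(\Box+2\partial_t+2c\cdot\nabla)=1-K.
\end{align}
The symbol of $K$ equals one at the origin and is $O((1+|\xi|)^{-n})$. Thus $K$ plays the role of the low frequency cut-off.

For $2j>d+1$, the retarded fundamental solution of $\Box^j$ is the Riesz kernel \cite{Rie49}. After multiplication by $m^{2j}e^{-\theta}$ it is integrable. Hence $R^j$ is convolution with
\begin{align}
\label{riesz}
\frac{m^{2j}e^{-\theta(z)}(t^2-|x|^2)^{j-\frac{d+1}2}}{\pi^{\frac{d-1}2}2^{2j-1}\Gamma(j)\Gamma(j-\frac{d-1}2)}\,1_{\{|x|\le t\}}.
\end{align}
We also write $K$ for the kernel of $K$. Since $R=(m^{-2}P)^{n-1}K$, we have $R=m^2e^{-\theta}\Box^{-1}e^\theta$, where $\Box^{-1}$ is the retarded inverse. All these operators are causal.

\subsection{Lemmas}

\begin{lemma}[Estimates for the heat-like part]
\label{lemK}
The kernel $K$ is nonnegative and $C^1$. It has integral one and mean $\bar z=(\bar t,\bar x)=2nm^{-2}(1,c)$, and $K+|\nabla_zK|+|\nabla_cK|\lesssim e^{-3\gamma t}1_{\{|x|\le t\}}$. Moreover:
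\begin{enumerate}
\item If $g\ge0$ and $z'\preceq z$, then $e^{-\theta(z-z')}Kg(z')\le Kg(z)$.
\item If $|\ell|\le\gamma$, then $\int K(z)e^{-\ell\cdot z}dz\le e^{-\ell\cdot\bar z+C|\ell|^2}$.
\item There is $\sigma_0>0$ such that the kernel $K^{*j}$ of $K^j$ satisfies
\begin{align*}
K^{*j}(z)\gtrsim j^{-C}e^{-C|z-j\bar z|^2/j}\quad\text{for }j\ge1,\ |z-j\bar z|\le\sigma_0j.
\end{align*}
\end{enumerate}
\end{lemma}

The proof is given in Appendix \ref{appA}. For $0<\eta\le\gamma$ we define a seminorm on the backward cone with vertex $z$ by
\begin{align*}
\|g\|_{z,\eta}=\sup_{s<t}e^{\eta(t-s)}\bigl\|e^{\theta(s,\cdot)-\theta(z)}g(s)\bigr\|_{L^2(B(x,t-s))}.
\end{align*}
Cover $B(x,t-s)$ by $O((1+t-s)^d)$ sets of diameter one. This gives, for bounded continuous $g_2$,
\begin{align}
\label{cover}
\|g_1g_2\|_{z,\eta}\le C_\eta\sup_{z'\preceq z}e^{-\theta(z-z')+2\eta(t-t')}g_1^\sharp(z')|g_2(z')|.
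\end{align}
By \eqref{theta}, the exponential factor is at most $e^{-2\gamma(t-t')}$. Also $g^\sharp(z)\lesssim\|g\|_{z+(1,0),\gamma}$. Hence $\sup_z\|g\|_{z,\gamma}$ is an equivalent norm on $X$.

\begin{lemma}[Estimates for the damped wave part]
\label{lemL}
For $g\in X$ and $0<\eta\le\gamma$,
\begin{align*}
\|Rg\|_{z,\eta}+\|R\nabla g\|_{z,\eta}+\|Lg\|_{z,\eta}+|Kg(z)|\le C_\eta\|g\|_{z,\eta}.
\end{align*}
\end{lemma}

\begin{proof}
By truncation we may assume that $g$ vanishes in the remote past. Put $B_s=B(x,t-s)$. The function $\psi=\Box^{-1}\div\phi$ solves a symmetric system $\partial_t\psi=\div\zeta$, $\partial_t\zeta=\nabla\psi+\phi$. The energy inequality on the cone gives
\begin{align*}
\|\psi(s)\|_{L^2(B_s)}\le\int_{-\infty}^s\|\phi(s')\|_{L^2(B_{s'})}ds'.
\end{align*}
For $\psi=\Box^{-1}\phi$ the same inequality holds with $\partial_t\psi$ on the left, and we integrate once more. Since $e^\theta\nabla g=\nabla(e^\theta g)+ce^\theta g$, the first two terms are at most $C\eta^{-2}\|g\|_{z,\eta}$. The bound for $L$ follows by composition. The bound for $K$ follows from the Schwarz inequality, because $e^\theta K$ grows polynomially.
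\end{proof}

Next we apply the usual multiplier $u+\partial_tu$ (compare \cite{HwTz02}) at one derivative below the energy level.

\begin{lemma}[Dissipation]
\label{lemE}
Let $J=(1-\Delta)^{-1}$, $y=J^{1/2}u$ and $\cE=\frac12\|u\|_{L^2}^2+\frac12\|y+\partial_ty\|_{L^2}^2$. If $\kappa\le2\gamma$, then $\cE(0)\lesssim I^2$ and
\begin{align*}
\cE'+2\gamma\bigl(\|\partial_ty\|_{L^2}^2+\|\nabla y\|_{L^2}^2\bigr)\le0\quad\text{for }t>0.
\end{align*}
Moreover, $\|L\Phi(u)\|_{L^2(\R^{1+d})}\lesssim\|\Phi'\|_{L^\infty}I$ for every Lipschitz map $\Phi:\R\to\R^d$.
\end{lemma}

\begin{proof}
The kernel of $J$ is an even probability density, and
\begin{align*}
\|\nabla J^{1/2}g\|_{L^2}^2=\frac12\iint J(x-x')|g(x)-g(x')|^2dx\,dx'.
\end{align*}
Hence
\begin{align}
\label{comp}
\|J^{1/2}\div\Phi(u)\|_{L^2_x}\le\|\Phi'\|_{L^\infty}\|\nabla y\|_{L^2_x}.
\end{align}
For $t>0$, $y$ is a finite energy solution of $\Box y+2\partial_ty=-2J^{1/2}\div f(u)$. Multiplying by $y+\partial_ty$, we obtain
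\begin{align*}
\cE'+\|\partial_ty\|_{L^2}^2+\|\nabla y\|_{L^2}^2\le2\beta\|\nabla y\|_{L^2}\|\partial_ty\|_{L^2}+2\int f(u)\cdot\nabla Ju\,dx.
\end{align*}
Put $q(u)=f(u)-f'(0)u$. The integrals of $u\nabla Ju$ and $q(Ju)\cdot\nabla Ju$ vanish. So the last term is at most
\begin{align*}
2\kappa\|u-Ju\|_{L^2}\|\nabla Ju\|_{L^2}\le\kappa\bigl(\|\Delta Ju\|_{L^2}^2+\|\nabla Ju\|_{L^2}^2\bigr)=\kappa\|\nabla y\|_{L^2}^2.
\end{align*}
This proves the differential inequality. The bound for $\cE(0)$ follows from $\partial_tu(0)=-\div v_0$. By \eqref{symbol}, $\Sigma J^{-1/2}$ is bounded on $L^2(\R^{1+d})$, so \eqref{comp} gives the last assertion.
\end{proof}

In particular $u\in X$, although with a bound that depends on $\eps$.

\subsection{Decomposition at a fixed level}
Fix $k\in\R$, and define the operators above with $c=f'(k)$. Put $w=u-k$, and define $b$ by
\begin{align*}
f(u)=f(k)+cw+bw,\qquad b=0\ \text{ where }w=0.
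\end{align*}
By \eqref{norm},
\begin{align}
\label{b}
|b|\le\kappa\min\{1,|w|\}.
\end{align}
Applying $\Sigma$ to \eqref{micro} and using \eqref{tele}, we get the decomposition
\begin{align}
\label{dec}
w=W+L(bw)+G,\qquad W=Kw,\quad G=\Sigma S.
\end{align}
Write $Lb$ for the operator $g\mapsto L(bg)$. For small $\kappa$, Lemma \ref{lemL} shows that $1-Lb$ is invertible on $X$ by a Neumann series. We set
\begin{align*}
H=K(1-Lb)^{-1},\qquad G_1=HG,\qquad g_k=(1-Lb)^{-1}|W|.
\end{align*}
The operator $H$ is linear and causal, and \eqref{dec} gives
\begin{align}
\label{WH}
W=HW+G_1.
\end{align}

\begin{lemma}
\label{lemH}
Let $0<\eta\le\gamma$, and let $\kappa$ be small depending on $\eta$. For bounded continuous $g$,
\begin{align}
\label{HK}
|(H-K)g(z)|\le C_\eta\kappa\sup_{z'\preceq z}e^{-\theta(z-z')+2\eta(t-t')}\min\{1,w^\sharp(z')\}|g(z')|.
\end{align}
Furthermore,
\begin{gather}
\label{G1}
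|G_1(z)|\lesssim Me^{-\gamma t^+},\\
\label{wW}
w^\sharp(z)\lesssim\sup_{t'\le t}e^{-\gamma|z-z'|}|W(z')|+Me^{-\gamma t^+},\\
\label{L2}
\|w-W\|_{L^2(\R^{1+d})}+\bigl\|g_k-|w|\bigr\|_{L^2(\R^{1+d})}\lesssim I.
\end{gather}
\end{lemma}

\begin{proof}
We have $H-K=K\sum_{j\ge1}(Lb)^j$, so $|(H-K)g(z)|\le C_\eta\|bg\|_{z,\eta}$ by Lemma \ref{lemL}. Now \eqref{cover} and \eqref{b} give \eqref{HK}.

The function $m^{-2}e^\theta RS$ vanishes for $t<0$. For $t>0$ it is the free wave with data
\begin{align*}
\bigl(e^{-c\cdot x}u_0,\ e^{-c\cdot x}(u_0-c\cdot v_0)-\div(e^{-c\cdot x}v_0)\bigr).
\end{align*}
The energy inequalities used for Lemma \ref{lemL} therefore yield, for $t>0$,
\begin{align}
\label{G}
\|RS\|_{z,\gamma}+\|G\|_{z,\gamma}\lesssim e^{-2\gamma t}\|(u_0,v_0)\|_{L^2(B(x,t))}\lesssim Me^{-\gamma t}.
\end{align}
This gives \eqref{G1}. For \eqref{wW}, use $w=(1-Lb)^{-1}(W+G)$. By causality we may replace $W+G$ by zero after time $t$. Then we apply \eqref{cover} and \eqref{G} at the vertex $z+(1,0)$.

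Squaring the first bound in \eqref{G} and integrating in $z$, we get $\|G\|_{L^2}\lesssim I$. Both $bw$ and $b|w|$ are Lipschitz functions of $u$. Hence Lemma \ref{lemE} and \eqref{dec} give $\|w-W\|_{L^2}\lesssim I$. Finally,
\begin{align*}
(1-Lb)(g_k-|w|)=|W|-|w|+L(b|w|).
\end{align*}
By \eqref{symbol}, the Neumann series also converges in $L^2(\R^{1+d})$. This proves \eqref{L2}.
\end{proof}

\section{Approximate positivity}
\label{sec3}

In this section $T_1\in[0,\infty]$, all points have time coordinate at most $T_1$, and we assume
\begin{align}
\label{boot}
w^\sharp(z)\le1\quad\text{for }t\le T_1.
\end{align}
By Lemma \ref{lemK}, $W$ and $KW^\pm$ are then bounded and Lipschitz on $\{t\le T_1\}$, with constants depending only on $d$ and $\beta$. We will twice use the following elementary fact. If $g\ge0$ is bounded by $C$ and $C$-Lipschitz on $B(z,1)\subset\R^{1+d}$, then
\begin{align}
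\label{lip}
g(z)^{d+2}\lesssim\int_{B(z,1)}g.
\end{align}

\subsection{Ancestors}
By Lemma \ref{lemK} (2) and Chebyshev's inequality, we can fix $C_2\ge\bar t+3$ such that
\begin{align}
\label{tail}
\int_{\{t>C_2j\}}K^{*i}\le e^{-j}\quad\text{for }1\le i\le j.
\end{align}

\begin{lemma}
\label{lemA}
There is $C_1\ge1$ with the following property. Let $0<\sigma\le\gamma$, and let $\kappa$ be small depending on $\sigma$. If $j\in\mathbb N$ and $t\ge C_2j$, then
\begin{align*}
|W(z)|\le e^{\sigma^2j}\sup_Q|W|+C_\sigma e^{-\sigma^2j/(4C_1)},
\end{align*}
where $Q$ is the closed cube with center $z-j\bar z$ and side $2\sigma j$.
\end{lemma}

\begin{proof}
For $g\ge0$ put
\begin{align*}
\cH g(z)=Kg(z)+C\kappa\sup_{z'\preceq z}e^{-2\gamma(t-t')}g(z'),
\end{align*}
with the constant of \eqref{HK} for $\eta=\gamma$. This operator is monotone, sublinear and causal. Let $C_1-1$ be the constant in Lemma \ref{lemK} (2), and let $\lambda=\sigma/(2C_1)$. If $\kappa$ is small depending on $\sigma$, then
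\begin{align}
\label{exp}
\cH(e^{\ell\cdot z})\le e^{-\ell\cdot\bar z+C_1\lambda^2}e^{\ell\cdot z}\quad\text{for }|\ell|\le\lambda.
\end{align}
By \eqref{WH}, \eqref{HK} and \eqref{G1}, we have $|W|\le\cH|W|+Ce^{-\lambda t}$. Iteration gives
\begin{align*}
|W(z)|\le\cH^j|W|(z)+C\sum_{i<j}\cH^i(e^{-\lambda t}).
\end{align*}
By \eqref{exp}, the sum is at most $je^{\lambda(\bar t+1)j-\lambda t}\le C_\sigma e^{-\lambda j}$. Since $W$ is bounded,
\begin{align*}
|W(z')|\le\sup_Q|W|+C\sum_\ell e^{\ell\cdot(z'-z+j\bar z)-\lambda\sigma j},
\end{align*}
where $\ell$ runs over the $2(d+1)$ vectors of length $\lambda$ along the coordinate axes. Applying \eqref{exp} $j$ times, we obtain
\begin{align*}
\cH^j|W|(z)\le e^{C_1\lambda^2j}\sup_Q|W|+Ce^{(C_1\lambda^2-\lambda\sigma)j}.
\end{align*}
As $\lambda\sigma-C_1\lambda^2=\sigma^2/(4C_1)\le\lambda$, the lemma follows.
\end{proof}

For $\delta>0$ define
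\begin{align*}
F=\max_\pm\bigl((1-3\delta)KW^\pm-W^\pm\bigr)^+.
\end{align*}
This function measures the amount by which $W^+$ or $W^-$ falls below its past average. It is bounded and Lipschitz, and
\begin{align}
\label{F}
W^\pm\ge(1-3\delta)KW^\pm-F.
\end{align}

\begin{lemma}
\label{lemT}
There are positive constants $\eta\le\gamma$, $\Lambda\ge1$, $r_0$ and $\delta_1$, depending only on $d$ and $\beta$, such that the following holds for $\delta\le\delta_1$ and small $\kappa$. Let $z'\preceq z$ and $r=t-t'$, and suppose that
\begin{align}
\label{bad}
r\ge r_0,\qquad w^\sharp(z')\ge e^{-2\eta r},\qquad W(z')>0.
\end{align}
Then at least one of the following holds:
\begin{enumerate}
\item[(a)] $t\le\Lambda r$;
\item[(b)] $F(z'')^{d+2}\ge e^{-\gamma r}$ for some $z''\preceq z$ with $t-t''\le\Lambda r$;
\item[(c)] $KW^+(z)\ge e^{-\gamma r}$.
\end{enumerate}
The same is true with $W$ replaced by $-W$.
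\end{lemma}

\begin{proof}
Let $\sigma\le\min\{\gamma,\sigma_0/(d+5)\}$ be a number to be chosen, and put
\begin{align*}
\eta=\frac{\sigma}{16C_1},\qquad\Lambda=2+\frac{2C_2}\sigma,\qquad\delta_1=\sigma^2,\qquad j=\lceil r/\sigma\rceil.
\end{align*}
Constants in exponents below are independent of $\sigma$. Constant prefactors and powers of $j$ are absorbed by taking $r_0$ large depending on $\sigma$. Suppose that (a) and (b) both fail.

\smallskip
\noindent{\bf Step 1: an ancestor of $z'$.}
We have $t'\ge r$ and $2\eta\le\gamma/8$. In \eqref{wW} at $z'$, the initial layer and the points at distance greater than $r$ contribute $O(e^{-\gamma r})$. Hence there is $z_1=(t_1,x_1)$ with
\begin{align*}
t_1\le t',\qquad|z_1-z'|\le r,\qquad|W(z_1)|\ge e^{-3\eta r}.
\end{align*}
Since (a) fails, $t_1\ge t-2r\ge C_2j$, and Lemma \ref{lemA} applies at $z_1$. Its error term is $O(e^{-4\eta r})$. So there is a point $z_2$ such that
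\begin{align*}
|z_1-z_2-j\bar z|\le\sqrt{d+1}\,\sigma j,\qquad|W(z_2)|\ge e^{-C\sigma r}.
\end{align*}
Let $V$ be the one of $W^+$, $W^-$ which is positive at $z_2$. By \eqref{lip},
\begin{align*}
\int_{B(z_2,1)}V\ge e^{-C\sigma r}.
\end{align*}

\smallskip
\noindent{\bf Step 2: its influence at $z$ and $z'$.}
Let $\zeta\in\{z,z'\}$. Every $z_3\in B(z_2,1)$ satisfies $|\zeta-z_3-j\bar z|\le(d+5)\sigma j$. By Lemma \ref{lemK} (3) and $\delta\le\sigma^2$,
\begin{align}
\label{lower}
(1-3\delta)^jK^jV(\zeta)\ge e^{-C_3\sigma r},
\end{align}
where $C_3=C_3(d,\beta)$. We now fix $\sigma$ so small that $C_3\sigma\le\gamma/(2d+4)$. Iterating \eqref{F}, we obtain
\begin{align}
\label{iter}
\min\{V,KV\}\ge(1-3\delta)^jK^jV-\sum_{i=0}^{j-1}K^iF.
\end{align}
Note that $r+C_2j\le\Lambda r$. The failure of (b) and \eqref{tail} therefore give
\begin{align*}
\sum_{i=0}^{j-1}K^iF(\zeta)\le j\bigl(e^{-\gamma r/(d+2)}+Ce^{-j}\bigr)\le\tfrac12e^{-C_3\sigma r}.
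\end{align*}
By \eqref{lower} and \eqref{iter}, both $V(z')$ and $KV(z)$ are at least $e^{-\gamma r}$. Since $W(z')>0$, the first of these bounds forces $V=W^+$. The second is then (c).
\end{proof}

\subsection{The error estimate}
We put $\mu=\gamma/\Lambda$ and fix $\delta\in(0,\delta_1]$ so small that, for all $|c|\le\beta$,
\begin{align}
\label{delta}
(1-3\delta)\int K(z)e^{\mu\min\{t,1\}}dz\ge1.
\end{align}
Define
\begin{align*}
\cM g(z)=\sup_{z'\preceq z}e^{-\mu(t-t')}g(z'),\qquad E=\max_\pm\bigl(|(H-K)W^\pm|-\delta KW^\pm\bigr)^+.
\end{align*}
Then $\cM^2=\cM$, $\cM(e^{-\mu t^+})=e^{-\mu t^+}$, and
\begin{align}
\label{E}
HW^\pm\ge(1-\delta)KW^\pm-E.
\end{align}

\begin{proposition}
\label{prop}
If $\kappa$ is small and \eqref{boot} holds, then
\begin{align*}
E\lesssim\kappa\bigl(\cM(F^{d+2})+e^{-\mu t^+}\bigr)\quad\text{for }t\le T_1.
\end{align*}
\end{proposition}

\begin{proof}
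With $\eta$ as in Lemma \ref{lemT}, let
\begin{align}
\label{N}
N_\pm(z)=\sup_{z'\preceq z}e^{-\theta(z-z')+2\eta(t-t')}w^\sharp(z')W^\pm(z').
\end{align}
These functions are bounded, and $|(H-K)W^\pm|\lesssim\kappa N_\pm$ by \eqref{HK}. We estimate $N_+$ by dividing the points $z'$ with $W(z')>0$ into two classes.

Suppose first that $z'$ satisfies \eqref{bad}. Its contribution to \eqref{N} is $O(e^{-2\gamma r})$. In the cases (a), (b), (c) of Lemma \ref{lemT}, $e^{-2\gamma r}$ is bounded by $e^{-\mu t^+}$, $\cM(F^{d+2})(z)$ and $KW^+(z)$, respectively.

Suppose next that \eqref{bad} fails. Then $e^{2\eta r}w^\sharp(z')\le e^{2\eta r_0}$, so the contribution is at most $Ce^{-\theta(z-z')}W^+(z')$. From $W=HW^+-HW^-+G_1$ and \eqref{E}, we get
\begin{align*}
W^+\le KW^++C\kappa N_++E+|G_1|.
\end{align*}
Evaluate this at $z'$ and multiply by $e^{-\theta(z-z')}$. We use Lemma \ref{lemK} (1) for the first term, and $e^{-\theta(z-z')}N_+(z')\le N_+(z)$ for the second. For the last two we use \eqref{theta} and \eqref{G1}. The contribution is thus at most
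\begin{align*}
C\bigl(KW^++\kappa N_++\cM E+e^{-\mu t^+}\bigr)(z).
\end{align*}

We absorb $C\kappa N_+$ and argue in the same way for $N_-$. This gives
\begin{align*}
|(H-K)W^\pm|\le C\kappa\bigl(KW^\pm+\cM E+\cM(F^{d+2})+e^{-\mu t^+}\bigr).
\end{align*}
If $C\kappa\le\delta$, it follows that $E\le C\kappa(\cM E+\cM(F^{d+2})+e^{-\mu t^+})$. The function $E$ is bounded, so we may apply $\cM$ and absorb $\cM E$.
\end{proof}

\section{Uniform bound and convergence}
\label{sec4}

\subsection{Uniform boundedness}
\label{sec4.1}

\begin{proof}[Proof of Theorem \ref{thm1}]
We choose small constants $A$, $M$ and $\kappa$ in this order, with $A|B(0,1)|^{1/2}\le1/2$. Suppose that $u^\sharp\le1/2$ for $t\le T_1<\infty$. Then \eqref{boot} holds for every $|k|\le A$.

Take $k=A$ and $\psi(t)=e^{-\mu(t+1)^+}$. By \eqref{delta}, $(1-3\delta)K\psi\ge\psi$ for $t\ge0$. We claim that
\begin{align}
\label{claim}
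-W\ge A\psi\quad\text{and}\quad-W\ge(1-3\delta)KW^-
\end{align}
for $t\le T_1$. This is true for $t\le0$, where $W=-A$. Let $t_2\in[0,T_1]$ be the largest time up to which \eqref{claim} holds. For $t\le t_2$ we have $W^+=F=0$. At $t=t_2$ we also have
\begin{align*}
(1-3\delta)KW^-\ge A\psi=Ae^{-\mu}e^{-\mu t}.
\end{align*}
By \eqref{WH}, \eqref{G1}, \eqref{E} and Proposition \ref{prop}, it follows that at $t=t_2$
\begin{align*}
-W\ge(1-\delta)KW^--C(\kappa+M)e^{-\mu t}\ge(1-2\delta)KW^-,
\end{align*}
provided that $C(\kappa+M)\le\delta Ae^{-\mu}$. Both inequalities in \eqref{claim} thus hold at $t_2$ with the margin $\delta A\psi(t_2)$, uniformly in $x$. Since $W$ and $KW^-$ are Lipschitz, $t_2=T_1$.

Write $K_{(k)}$ for the operator $K$ with $c=f'(k)$. The claim and its analogue for $k=-A$ give
\begin{align}
\label{max}
K_{(A)}u\le A,\qquad K_{(-A)}u\ge-A
\end{align}
for $t\le T_1$. By Lemma \ref{lemK} and \eqref{norm}, $|K_{(A)}u-K_{(-A)}u|\lesssim\kappa$. Hence $|W|\le2A+C\kappa$ for $k=A$, and \eqref{wW} yields
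\begin{align*}
u^\sharp\le C(A+\kappa+M)\le1/4\quad\text{for }t\le T_1
\end{align*}
if the constants are small enough. The function $t\mapsto\sup_xu^\sharp(t,x)$ is continuous on $[0,\infty)$, and it is at most $1/4$ at $t=0$. Therefore $u^\sharp\le1/4$ and \eqref{max} hold for all times. Undoing the normalization proves the theorem.
\end{proof}

\subsection{The entropy inequality}

\begin{proposition}
\label{propent}
Let $|k|\le A$ and $\Omega=\Sigma\omega$, where $\omega(z)=\exp(-\frac\mu4(1+|z|^2)^{1/2})$. Then $\Omega\in\cS(\R^{1+d})$, $\int\Omega>0$, and
\begin{align}
\label{ent}
\Omega*\bigl[\Box g_k+2\partial_tg_k+2\div((c+b)g_k)\bigr]\le Ce^{-\mu t^+/8}.
\end{align}
\end{proposition}

\begin{proof}
The symbol of $R$ is one at the origin, so $\int\Omega=nm^{-2}\int\omega>0$. By Section \ref{sec4.1}, \eqref{boot} holds with $T_1=\infty$. Put
\begin{align*}
D=\min_\pm\,(HW^\pm+G_1^\pm).
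\end{align*}
By \eqref{WH}, $W$ is the difference of the two functions in this minimum. Hence
\begin{align}
\label{D}
W^\pm=HW^\pm+G_1^\pm-D.
\end{align}
From \eqref{E} we get $D+E\ge0$ and $W^\pm\ge(1-\delta)KW^\pm-(D+E)$. Consequently
\begin{align*}
F\le D+E.
\end{align*}

By \eqref{lip}, $\cM(F^{d+2})\lesssim\omega_1*F$ with $\omega_1(z)=e^{-\mu|z|/2}$. Since $\omega*\omega_1\lesssim\omega$, Proposition \ref{prop} gives
\begin{align*}
\omega*E\le C\kappa\bigl(\omega*F+e^{-\mu t^+/8}\bigr).
\end{align*}
For $C\kappa\le1$ we conclude that
\begin{align*}
\omega*D\ge\omega*F-\omega*E\ge-e^{-\mu t^+/8}.
\end{align*}
Adding the two identities \eqref{D} and using \eqref{G1}, we obtain
\begin{align*}
\omega*(|W|-H|W|)=\omega*(|G_1|-2D)\lesssim e^{-\mu t^+/8}.
\end{align*}
Finally, the definition of $g_k$ and \eqref{tele} show that
\begin{align*}
|W|-H|W|=g_k-L(bg_k)-Kg_k=\Sigma\bigl[\Box g_k+2\partial_tg_k+2\div((c+b)g_k)\bigr].
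\end{align*}
This proves \eqref{ent}.
\end{proof}

\subsection{Compactness method for the convergence}
\label{sec4.3}

We use the following theorem of DiPerna \cite{DiP85} (see also \cite{Sze89}). Let $u_0\in L^1\cap L^\infty$. Let $\nu_{t,x}$ be a Young measure on $(0,\infty)\times\R^d$, with values supported in a fixed bounded interval, such that $\langle\nu,|\lambda|\rangle\in L^\infty_{\rm loc}([0,\infty);L^1)$. Suppose that
\begin{gather}
\label{mv1}
\partial_t\langle\nu,|\lambda-k|\rangle+\div\langle\nu,\sgn(\lambda-k)(f(\lambda)-f(k))\rangle\le0\quad\text{for all }k\in\R,\\
\label{mv2}
\lim_{T\to0}\frac1T\int_0^T\!\!\int\langle\nu_{t,x},|\lambda-u_0(x)|\rangle\,dx\,dt=0.
\end{gather}
Then $\nu_{t,x}$ is almost everywhere the Dirac mass at the entropy solution.

\begin{proof}[Proof of Theorem \ref{thm2}]
We return to the original scale, keeping the other normalizations, and put $h=2\eps$. The supports of the $u_\eps$ lie in a fixed cone. We have $I=O(h^{-d/2})$, while space-time $L^2$-norms are multiplied by $h^{(d+1)/2}$. Thus every space-time bound $\lesssim I$ in Section \ref{sec2} becomes $O(h^{1/2})$.

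\smallskip
\noindent{\bf The entropy inequalities.}
By \eqref{max} and \eqref{L2}, $(|u_\eps|-A)^+\to0$ in $L^2(\R^{1+d})$. Hence a subsequence of $u_\eps$ generates a Young measure $\nu$ supported in $[-A,A]$.

Fix $|k|\le A$. Let $g_\eps(z)=g_k(z/h)$ and $j_\eps(z)=((c+b)g_k)(z/h)$. Since $(c+b)|w|=\sgn(w)(f(k+w)-f(k))$, \eqref{L2} gives
\begin{align*}
g_\eps-|u_\eps-k|\to0,\qquad j_\eps-\sgn(u_\eps-k)(f(u_\eps)-f(k))\to0
\end{align*}
in $L^2(\R^{1+d})$. With $\Omega_h=h^{-d-1}\Omega(\cdot/h)$, the inequality \eqref{ent} reads
\begin{align*}
\Omega_h*\Bigl[\frac h2\Box g_\eps+\partial_tg_\eps+\div j_\eps\Bigr]\le Ch^{-1}e^{-\mu t^+/(8h)}.
\end{align*}
Test this against $0\le\phi\in C_0^\infty((0,\infty)\times\R^d)$. The right-hand side tends to zero, and $\Omega_h(-\cdot)*\phi\to(\int\Omega)\phi$ in $\cS$. Since $\int\Omega>0$, we obtain \eqref{mv1} for $|k|\le A$. For $|k|>A$, \eqref{mv1} coincides with the case $k=A\sgn k$.

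\smallskip
\noindent{\bf The initial condition.}
Put
\begin{align*}
p_\eps=(1-h^2\Delta)^{-1/2}(u_\eps+h\partial_tu_\eps),\qquad\cE_\eps=\tfrac12\|u_\eps\|_{L^2}^2+\tfrac12\|p_\eps\|_{L^2}^2.
\end{align*}
By Lemma \ref{lemE}, $\cE_\eps$ is nonincreasing. In the notation of that lemma we have $\|J^{1/2}u-u\|_{L^2}\le\|\nabla y\|_{L^2}$, so the lemma also gives $p_\eps-u_\eps\to0$ in $L^2((0,\infty)\times\R^d)$. The operators $h(1-h^2\Delta)^{-1/2}\div$ are uniformly bounded on $L^2$ and tend strongly to zero. Hence $p_\eps(0)\to u_0$ and $\cE_\eps(0)\to\|u_0\|_{L^2}^2$. It follows that
\begin{align*}
\int\langle\nu_{t,x},\lambda^2\rangle\,dx\le\|u_0\|_{L^2}^2\quad\text{for almost every }t>0.
\end{align*}

From $\eps\partial_tv_\eps+v_\eps=f(u_\eps)-\eps\nabla u_\eps$ we see that $v_\eps$ is bounded in $L^\infty_tH^{-1}$. So $\partial_tu_\eps$ is bounded in $L^\infty_tH^{-2}$. Along a subsequence, $u_\eps(t)$ therefore converges weakly in $L^2$, locally uniformly in $t$. The limit $\tilde u(t)=\langle\nu_{t,\cdot},\lambda\rangle$ is weakly continuous, and $\tilde u(0)=u_0$. Thus, for almost every $t$,
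\begin{align*}
\int\langle\nu_{t,x},|\lambda-u_0|^2\rangle\,dx\le2\int u_0(u_0-\tilde u(t))\,dx,
\end{align*}
and the right-hand side tends to zero with $t$. Since the supports are bounded, \eqref{mv2} follows.

\smallskip
\noindent{\bf Conclusion.}
By DiPerna's theorem, the whole family $u_\eps$ converges to the entropy solution $u$ in $L^2((0,T)\times\R^d)$ for every $T$. The monotone functions $\cE_\eps$ then converge to the continuous function $\|u(t)\|_{L^2}^2$ in $L^1_{\rm loc}$ and at $t=0$, hence locally uniformly. If $t_\eps\to t$, both $u_\eps(t_\eps)$ and $p_\eps(t_\eps)$ converge weakly to $u(t)$. The convergence of $\cE_\eps(t_\eps)$ makes both limits strong. This is the required uniform convergence.
\end{proof}

\subsection{The case of a general smooth flux}

\begin{proof}[Proof of Theorem \ref{thm3}]
We normalize $a=M=1$, $\bar u=0$ and $f(0)=0$. By finite speed of propagation, we may cut off $(u_0,v_0)$ outside a large ball before mollifying. Let $c=f'(0)$. Take $\chi\in C_0^\infty((-2,2))$ equal to one on $[-1,1]$, and put
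\begin{align*}
q(r)=\chi(r/C_*)(f(r)-cr),\qquad\tilde f(r)=cr+q(r).
\end{align*}
By \eqref{flux2}, the derivatives of $q$ up to order $s$ are at most $C(C_*)\kappa_*$. For any given $C_*$ and small $\kappa_*$, Theorems \ref{thm1} and \ref{thm2} thus apply to $\tilde f$, with $(1+\beta)/2$ in place of $\beta$. The corresponding solution is smooth as long as it stays bounded. It suffices to prove $|u_\eps|\le C_*$, because $\tilde f=f$ on $[-C_*,C_*]$.

We use the variables of \eqref{micro}, and allow constants to depend also on $\rho$ and $s$. The derivatives of the data up to order $s$ are bounded independently of $\eps$. Put
\begin{align*}
\|g\|_{Y_j(t)}=\sup_{t'\le t,\ x\in\R^d}\|g(t')\|_{H^j(B(x,1))}.
\end{align*}
Theorem \ref{thm1} gives $\|u\|_{Y_0(t)}\lesssim1$. We differentiate the identity
\begin{align*}
u=Ru-2m^{-2}R\div q(u)+m^{-2}RS
\end{align*}
in $x$. Lemma \ref{lemL} and \eqref{G} give
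\begin{align*}
\|u\|_{Y_s(t)}\lesssim\|u\|_{Y_{s-1}(t)}+\|q(u)\|_{Y_s(t)}+1.
\end{align*}
Interpolating $Y_{s-1}$ between $Y_0$ and $Y_s$, we obtain
\begin{align*}
\|u\|_{Y_s(t)}\le C_4\bigl(1+\|q(u)\|_{Y_s(t)}\bigr).
\end{align*}
Here $C_4$ is independent of $C_*$, and we may assume $\|u\|_{Y_s(0)}\le C_4$.

By the Sobolev embedding, choose $C_*$ so that $\|u\|_{Y_s(t)}\le3C_4$ implies $|u|\le C_*$ up to time $t$. While this bound holds, the chain rule in $H^s$ gives $\|q(u)\|_{Y_s(t)}\le C(C_*)\kappa_*\le1$ for small $\kappa_*$. Hence $\|u\|_{Y_s(t)}\le2C_4$. A continuity argument completes the proof.
\end{proof}

\appendix
\section{Properties of the kernel}
\label{appA}

\begin{proof}[Proof of Lemma \ref{lemK}]
For $j=n$, the exponent in \eqref{riesz} is $(d+3)/2\ge2$. This and \eqref{theta} give the regularity and the pointwise bounds. The integral and the mean are read off from the expansion of the symbol $(m^2/p)^n$ at the origin.

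(1) If $z''\preceq z'\preceq z$, then
\begin{align*}
(t'-t'')^2-|x'-x''|^2\le(t-t'')^2-|x-x''|^2.
\end{align*}
Hence $e^{-\theta(z-z')}K(z'-z'')\le K(z-z'')$. Multiply by $g(z'')$ and integrate.

(2) The function $\ell\mapsto\log\int Ke^{-\ell\cdot z}dz$ has bounded second derivatives on $\{|\ell|\le\gamma\}$. At the origin its value is $0$ and its gradient is $-\bar z$. Taylor's formula gives the bound.

(3) Let $N=nj$ and $\zeta_0=2m^{-2}(1,c)$, so that $j\bar z=N\zeta_0$. Let $\zeta=(t,x)$ range over a small neighborhood of $\zeta_0$ inside the open forward cone. Stirling's formula and \eqref{riesz} give
\begin{align*}
\log K^{*j}(N\zeta)=N\varphi(\zeta)+O(\log N),\qquad\varphi(\zeta)=2-\theta(\zeta)+\log\frac{m^2(t^2-|x|^2)}4.
\end{align*}
At $\zeta_0$ we have $\theta=2$ and $t^2-|x|^2=4m^{-2}$. Thus $\varphi(\zeta_0)=0$ and
\begin{align*}
\nabla\varphi(\zeta_0)=(-1,c)+(1,-c)=0.
\end{align*}
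Therefore $\varphi(\zeta)\ge-C|\zeta-\zeta_0|^2$ near $\zeta_0$, uniformly for $|c|\le\beta$. This proves (3).
\end{proof}

\end{document}
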